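# Hook formulas for Newton strata and the class of the supersingular locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the cycle class of every Newton stratum on the moduli space of principally polarized abelian varieties in characteristic $p$, and on unitary Shimura varieties of any signature at a split prime. It is a single Schubert class multiplied by $\prod(p^h-1)$, where $h$ runs over the hook lengths of the diagram under the Newton polygon. This gives the class of the supersingular locus of $\mathcal A_g$ for all $g$, extending Deuring's mass formula. For unitary groups of any signature at an inert prime, we determine the span of the Chern numbers of the supersingular components.

## 1. Introduction

Fox and Imai [FI] describe dense open subsets of the supersingular components for $\mathrm{GU}(2,n-2)$ at an inert prime. Li and Oort [LO] do the same for $\mathcal A_g$. In both cases the difficulty lies in the closures, which are left open in [FHI] even for signature $(2,n-2)$. Yet mass formulas and the Tate conjecture concern the closed cycles. We study their classes by methods that need no description of the closures.

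**Previous results.** The classes of Ekedahl–Oort strata, including the $p$-rank strata, are known by van der Geer [G], Ekedahl–van der Geer [EG] and Wedhorn–Ziegler [WZ]. Most Newton strata are not unions of these. The class of the supersingular locus $S_g\subset\mathcal A_g$ is known for $g\le3$ [G]. Van der Geer and Harashita [GH] propose a formula for $g=4$, and one for all $g$ up to an undetermined factor. They leave open whether the other Newton strata are tautological. For unpolarized $p$-divisible groups this follows from Brokemper's work [Br], without a formula.

### Diagrams

Let $k=\overline{\mathbb F}_p$. A $p$-divisible group has *type* $(a,b)$ if it has dimension $a$ and height $a+b$. Suppose $X$ is isogenous to a sum of isoclinic groups of types $(a_i,b_i)$. Let $\Delta(X)$ be the Minkowski sum of $\mathbb R_{\ge0}^2$ and the segments joining $(a_i,0)$ to $(0,b_i)$.

This region encodes the Newton polygon, up to an affine change of coordinates, and ignores ordinary summands. For a fixed type, the polygon of $X$ lies on or above a polygon $\xi$ exactly when $\Delta(X)\subset\Delta(\xi)$. Moreover
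$$\Delta(X\oplus X')=\Delta(X)+\Delta(X'),\qquad (a,0),(0,b)\in\Delta(X)\ \text{ if $X$ has type }(a,b).\tag{1}$$

The *diagram* of $\xi$ is $\alpha=\mathbb Z_{\ge0}^2\smallsetminus\Delta(\xi)$. We view it as the partition with parts $\alpha_{r+1}=\#\{s:(r,s)\in\alpha\}$. If $\xi$ is symmetric, its *shifted diagram* is the strict partition $\kappa$ with $\kappa_{r+1}=\#\{s\ge r:(r,s)\in\alpha\}$. Put
$$H_\alpha=\prod_{\square\in\alpha}(p^{h(\square)}-1),\qquad 
H^{\rm sh}_\kappa=\prod_i\prod_{l=1}^{\kappa_i}(p^l-1)\prod_{i<j}\frac{p^{\kappa_i+\kappa_j}-1}{p^{\kappa_i-\kappa_j}-1}.$$
Here $h(\square)$ is the hook length, and $H^{\rm sh}_\kappa$ is the analogous product over shifted hook lengths.

For a vector bundle $E$ with Chern classes $c_i$, let $s_\nu(E)$ be the Schur polynomial in its Chern roots. For strict $\nu$, padded with a zero to even length if necessary, put
$$Q_\nu(E)=\operatorname{Pf}(Q_{\nu_i,\nu_j})_{i<j},\qquad Q_{i,j}=c_ic_j+2\sum_{l=1}^j(-1)^lc_{i+l}c_{j-l}.$$
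These polynomials give the Schubert classes of the ordinary and Lagrangian Grassmannians [Pr].

### Results

Let $\mathcal A_g$ be the moduli space over $k$, with a prime-to-$p$ level structure of level at least $3$. Let $\widetilde{\mathcal A}_g$ be a smooth toroidal compactification, $\mathbb E$ the Hodge bundle, and $\lambda_i=c_i(\mathbb E)$. In any family, $N_\xi$ denotes the **reduced** closed locus where the Newton polygon lies on or above $\xi$.

**Theorem A.** *For all $p$, all $g$, and every symmetric Newton polygon $\xi$ with shifted diagram $\kappa$,*
$$[N_\xi]=H^{\rm sh}_\kappa\,Q_\kappa(\mathbb E)\quad\text{in }\mathrm{CH}^*(\mathcal A_g)_{\mathbb Q}.$$
*If $\xi$ has $p$-rank zero, so that $N_\xi$ is complete, the formula holds in $\mathrm{CH}^*(\widetilde{\mathcal A}_g)_{\mathbb Q}$.*

Put $m_i=\prod_{j=1}^i(p^j+(-1)^j)$ for odd $i$, and $m_i=\prod_{j=1}^{i/2}(p^{4j-2}-1)$ for even $i$.

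**Corollary.** *In $\mathrm{CH}^*(\widetilde{\mathcal A}_g)_{\mathbb Q}$,*
$$[S_g]=m_1m_2\cdots m_g\;Q_{(g,\,g-2,\,g-4,\dots)}(\mathbb E).$$
*Let $C$ be an irreducible component of $S_g$ and $\nu$ a strict partition of $\dim C$. Then $\int_CQ_\nu(\mathbb E)$ equals $m_1\cdots m_{g-1}$ if $\nu=(g-1,g-3,\dots)$, and is zero otherwise.*

For $g\le3$ this recovers the known formulas. The next cases are
$$[S_4]=(p-1)^2(p^2-1)(p^3-1)(p^4-1)(p^6-1)\,\lambda_4\lambda_2,$$
$$[S_5]=(p-1)^3(p^3-1)^2(p^4-1)(p^5-1)(p^6-1)(p^8-1)\,\lambda_5(\lambda_3\lambda_1-2\lambda_4).$$
These **disagree with Theorems 1.1 and 1.2 of [GH]** (arXiv version). Our constant for $g=4$ is $p+1$ times theirs, and $[S_5]$ is not a multiple of $\lambda_5\lambda_3\lambda_1$. Section 6 includes an independent check for $g=4$.

Call a $p$-divisible group over a smooth $k$-variety $S$ *versal* if the completion of $S$ at each closed point is formally smooth over the deformation space of the fibre.

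**Theorem B.** *Let $X/S$ be versal of type $(a,b)$, and let $\omega=(\operatorname{Lie}X)^\vee$. For every Newton polygon $\xi$ of this type, with diagram $\alpha$,*
$$[N_\xi]=H_\alpha\,s_\alpha(\omega)\quad\text{in }\mathrm{CH}^*(S)_{\mathbb Q}.$$

By Serre–Tate theory this applies to unitary Shimura varieties of signature $(a,b)$ with good reduction at a split prime.

Now let $p$ be odd and inert, as in [FI], and let the signature $(a,b)$ be arbitrary. The reduced supersingular Rapoport–Zink space has pure dimension $\lfloor ab/2\rfloor$ [Ha]. Its irreducible components are projective. Under the group of self-quasi-isogenies they form
$$\rho=\binom{\lfloor a/2\rfloor+\lfloor b/2\rfloor}{\lfloor a/2\rfloor}$$
orbits ([XZ], [Ni], [ZZ]; see also [TY]).

Call a partition $\nu$ with at most $a$ rows and $b$ columns *balanced* if $\nu_i+\nu_{a+1-i}=b$ whenever $2i\ne a+1$, and $\nu_{(a+1)/2}=\lfloor b/2\rfloor$ when $a$ is odd. There are exactly $\rho$ balanced partitions. Let $\mathcal R$ be the rank $a$ eigenbundle of the Hodge bundle.

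**Theorem C.** *For every irreducible component $C$, we have $\int_Cs_\nu(\mathcal R)=0$ unless $\nu$ is balanced. The $\rho\times\rho$ matrix $\big(\int_Cs_\nu(\mathcal R)\big)$, indexed by orbits of components and balanced partitions, is invertible.*

In particular, the $\lfloor n/2\rfloor$ families of Fox–Imai have linearly independent Chern numbers. For even $ab$, the independence is akin to the nondegeneracy theorem of Xiao–Zhu [XZ]. In the inert case we determine the span of the rows of this matrix, but not its individual entries.

The proofs of Theorems A and B occupy §§2–6. They follow the idea of Rimányi's restriction method for Thom polynomials [Ri]. The class is a universal polynomial, families that avoid the stratum determine it up to a scalar, and points with large automorphism groups determine the scalar.

## 2. The stack of truncated displays

We treat two cases together.

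* **(L)** $G=\mathrm{GL}_{a+b}$, for $p$-divisible groups of type $(a,b)$.
* **(S)** $G=\mathrm{Sp}_{2g}$ and $a=b=g$, for principally polarized groups.

Use the basis $e_0,\dots,e_{a-1},f_0,\dots,f_{b-1}$, which in case (S) is symplectic with $\langle e_r,f_s\rangle=\delta_{rs}$. Let $\sigma$ and $v$ be the Frobenius and Verschiebung of Witt vectors. For a $k$-algebra $R$ put $L_mG(R)=G(W_m(R))$.

Let $\Gamma\subset L_{m+1}G$ be the subgroup of matrices $h$ as below, and define $\Phi:\Gamma\to L_mG$ by
$$h=\begin{pmatrix}A&v(B)\\ C&D\end{pmatrix},\qquad \Phi(h)=\begin{pmatrix}\sigma A&B\\ p\,\sigma C&\sigma D\end{pmatrix}.$$
The group $\Gamma$ acts on $L_mG$ by $y\mapsto hy\Phi(h)^{-1}$. The smooth quotient stack $\mathcal D=[L_mG/\Gamma]$ is a stack of truncated displays (cf. [La], [Ho]). We write $\mathcal D_{a,b}$ or $\mathcal D_g$ to specify the case. Its Chow groups are the equivariant Chow groups of [EdG].

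An element $y\in G(W(k))$ represents the covariant Dieudonné module with $F=y\cdot\mathrm{diag}(1_a,p1_b)\,\sigma$. The block $A$ modulo $v$ defines a vector bundle $\mathrm{Lie}$ on $\mathcal D$, whose dual we call $\omega$. Lau's display functor is compatible with duality [La, §2.2]. So in both cases a family over $S$ gives a morphism $S\to\mathcal D$, under which $\omega$ pulls back to the Hodge bundle.

Let $U$ be the affine space of $a\times b$ matrices $t$, symmetric in case (S). Put $u(t)=\begin{pmatrix}1&[t]\\0&1\end{pmatrix}$, with Teichmüller entries. Write $\mathrm{Def}(X)$ for the universal deformation space in characteristic $p$, polarized in case (S).

**Lemma 1.** *For $y\in G(W(k))$, the map $U\to\mathcal D$, $t\mapsto u(t)y$, is smooth at $0$. Each map $\mathrm{Def}(X)\to\mathcal D$ is formally smooth. Hence $S\to\mathcal D$ is smooth for a versal family, and $\mathcal A_g\to\mathcal D_g$ is smooth.*

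This is essentially contained in [La, Theorem A] and [Ho]. We recall the argument.

*Proof.* Over $k[\epsilon]$ we have $\operatorname{Lie}L_mG=\bigoplus_{i<m}v^i[\epsilon\mathfrak g]$, and $\mathrm{Ad}(y)$ preserves each summand. After right translation, the differential of $(t,h)\mapsto h\,u(t)y\,\Phi(h)^{-1}$ is
$$(t,h)\mapsto t+h-\mathrm{Ad}(y)\,d\Phi(h).$$
Since $\sigma$ kills $W(\epsilon k)$, the map $d\Phi$ lowers $i$ by one and kills the part with $i=0$. That part of $\operatorname{Lie}\Gamma$, together with $t$, fills the summand $i=0$. Induction on $i$ shows that the differential is surjective.

By Grothendieck–Messing theory and [La, §§2.3–2.4], the first-order deformations of a group with display $y$ have the displays $u(\epsilon t)y$. The same surjectivity therefore gives the other assertions. ∎

We always take $m$ large enough that the Newton polygon depends only on $y\bmod p^m$ [La, §1.4]. Then $N_\xi\subset\mathcal D$ is a reduced closed substack. By Lemma 1 it pulls back to the reduced stratum on each deformation space and each versal base.

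Fix $\xi$ and set
$$(\pi,P_\nu,H)=(\alpha,s_\nu,H_\alpha)\ \text{ in case (L)},\qquad(\pi,P_\nu,H)=(\kappa,Q_\nu,H^{\rm sh}_\kappa)\ \text{ in case (S)}.$$
All partitions are strict in case (S). Oort's dimension formula [O2, Theorems 3.2 and 3.3] says that the stratum in a deformation space, if nonempty, has pure codimension $d=|\pi|$. The same therefore holds in $\mathcal D$. We shall prove
$$[N_\xi]=H\,P_\pi(\omega)\quad\text{in }\mathrm{CH}^d(\mathcal D)\otimes\Lambda,\qquad \Lambda=\mathbb Z\Big[\tfrac1p,\tfrac1{p-1},\dots,\tfrac1{p^d-1}\Big].\tag{2}$$
By flat pullback, (2) implies Theorem B and the first part of Theorem A. We may assume $d>0$.

**The Chow ring.** Reduction modulo $v$ maps $\Gamma$, via $(h,\Phi(h))$, onto the zip group $E\subset G\times G$, with split unipotent kernel. This gives a smooth map to the zip stack,
$$\theta:\mathcal D\to\mathcal Z=[G/E].$$
The map $L_mG\to G$ is an equivariant tower of affine bundles. By homotopy invariance,
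$$\theta^*:\mathrm{CH}_*(\mathcal V)\xrightarrow{\ \sim\ }\mathrm{CH}_*(\theta^{-1}\mathcal V)\quad\text{for every closed }\mathcal V\subset\mathcal Z.\tag{3}$$

Brokemper [Br] computes $\mathrm{CH}^*(\mathcal Z)$ integrally for special groups, which include products of general linear and symplectic groups. It is the ring of Weyl invariants of the Levi subgroup, modulo the elements $(p^i-1)f$, where $f$ is a Weyl invariant of $G$ of degree $i>0$. After tensoring with $\Lambda$, in degrees at most $d$, this is Borel's presentation of the cohomology of the corresponding Grassmannian. We obtain the following.

**Lemma 2.** *In degrees at most $d$, the ring $\mathrm{CH}^*(\mathcal D)\otimes\Lambda$ is free over $\Lambda$ on the classes $P_\nu(\omega)$, where $\nu$ fits in an $a\times b$ rectangle in case (L), and $\nu_1\le g$ in case (S). The other $P_\nu(\omega)$ vanish. The standard bundle of rank $a+b$ has trivial Chern classes in these degrees. For a product of such stacks one obtains the tensor product.* ∎

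## 3. The class is a universal polynomial

Adding a constant ordinary group gives maps $\iota:\mathcal D_{a,b}\to\mathcal D_{a',b'}$ for $a'\ge a$, $b'\ge b$, and $\iota:\mathcal D_g\to\mathcal D_{g'}$ for $g'\ge g$. We keep the name $\xi$ for the enlarged polygon, which has the same diagram.

**Lemma 3.** $\iota^*[N_\xi]=[N_\xi]$.

*Proof.* Write $X/k$ as the sum of an ordinary group and a local-local group $X_0$. The universal deformation of $X$ has a canonical filtration with a multiplicative subgroup, an étale quotient, and a middle piece deforming $X_0$. In case (S) the middle piece inherits a principal polarization. This defines
$$r_X:\mathrm{Def}(X)\to\mathrm{Def}(X_0).$$
Both spaces are formally smooth and $r_X$ has a section, so $r_X$ is formally smooth. It also preserves $\Delta$ at every point. Thus the reduced stratum in $\mathrm{Def}(X)$ is the scheme-theoretic inverse image of the reduced stratum in $\mathrm{Def}(X_0)$.

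Since $r_{\iota X}\circ\iota=r_X$, it follows that $\iota^{-1}N_\xi=N_\xi$ scheme-theoretically. This inverse image is reduced and has the expected codimension $d$. All intersection multiplicities are therefore one [Fu, Proposition 7.1]. ∎

The bundle $\iota^*\omega$ is the sum of $\omega$ and a trivial bundle. By Lemmas 2 and 3 there are unique $c_\nu\in\Lambda$ such that
$$[N_\xi]=\sum_{|\nu|=d}c_\nu P_\nu(\omega)\tag{4}$$
holds for the original type and all larger types. These coefficients do not depend on $m$, because the truncation maps are smooth and preserve the strata and $\omega$.

## 4. Only one Schubert class occurs

**Proposition 4.** *We have $c_\nu=0$ for $\nu\ne\pi$.*

*Proof.* Fix $r\ge0$ with $\pi_{r+1}>0$ and put $j=\pi_{r+1}-1$. We show that $c_\nu=0$ whenever $\nu_{r+1}\le j$. This suffices: if $c_\nu\neq0$, then $\nu\supset\pi$, and the two partitions have the same size.

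Take $l\ge d$ large, and consider
$$\begin{aligned}
\text{(L)}\quad&\mathcal D_{r,l}\times\mathcal D_{l,j}\to\mathcal D_{r+l,\,l+j},&&(X_1,X_2)\mapsto X_1\oplus X_2,\\
\text{(S)}\quad&\mathcal D_{r,l}\times\mathcal D_j\to\mathcal D_{r+l+j},&&(X_1,X_2)\mapsto X_1\oplus X_1^t\oplus X_2,
\end{aligned}$$
where $X_1^t$ is the Serre dual. By (1), the region $\Delta$ of any group in the image contains $(r,j)$ in case (L), and $(r,r+j)$ in case (S). This point belongs to $\alpha$, so it does not lie in $\Delta(\xi)$. The image therefore avoids $N_\xi$, and the pullback of (4) is zero.

Let $\omega_1,\omega_2$ be the Hodge bundles of the two factors, and let $x_1,\dots,x_r$ be the Chern roots of $\omega_1$. In degrees at most $d$, Lemma 2 gives the following descriptions of the rational Chow rings.

* The ring of the first factor is the ring of symmetric polynomials in $x_1,\dots,x_r$, with no relations.
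* The ring of the second factor has basis $P_\tau(\omega_2)$ with $\tau_1\le j$. If $\tau_1>j$, then $P_\tau(\omega_2)=0$.

The class $P_\nu(\omega)$ pulls back to the image of the symmetric function $P_\nu(x_1,\dots,x_r,z_1,z_2,\dots)$ under the substitution $P_\tau(z)\mapsto P_\tau(\omega_2)$. This is clear in case (L). In case (S), the Hodge sequence of $X_1$ gives $c(\omega_{X_1^t})=\prod(1-x_i)^{-1}$. Hence
$$c(\omega)=\prod_{i=1}^r\frac{1+x_i}{1-x_i}\cdot c(\omega_2),$$
and the first factor is the generating function that defines Schur's $Q$-functions.

Both families of symmetric functions satisfy a branching rule [Ma, I.5, III.5, III.8]:
$$P_\nu(x_1,z)=\sum_{\nu_1\ge\tau_1\ge\nu_2\ge\tau_2\ge\cdots}\gamma_{\nu\tau}\,x_1^{|\nu|-|\tau|}P_\tau(z),\qquad\gamma_{\nu\tau}>0.$$
Applying it $r$ times shows two things about $P_\nu(x_1,\dots,x_r,z)$.

1. Every $P_\tau(z)$ that occurs has $\tau_1\ge\nu_{r+1}$.
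2. The lexicographically largest monomial in $x$ is $x_1^{\nu_1}\cdots x_r^{\nu_r}$. Its coefficient is a positive multiple of $P_{(\nu_{r+1},\nu_{r+2},\dots)}(z)$.

By the first statement, $P_\nu(\omega)$ pulls back to zero if $\nu_{r+1}>j$. By the second, the pullbacks with $\nu_{r+1}\le j$ are linearly independent. Their coefficients in (4) must vanish. ∎

Thus $[N_\xi]=c\,P_\pi(\omega)$, with one constant $c\in\Lambda$ for all large types.

## 5. The constant

We restrict this identity to a point with a large cyclic automorphism group. This gives a congruence for $c$, whose modulus grows with the height.

Put $n=a+b$, and let $y_0\in G(\mathbb Z_p)$ be the signed cycle
$$e_0\mapsto e_1\mapsto\cdots\mapsto e_{a-1}\mapsto f_0\mapsto\cdots\mapsto f_{b-1}\mapsto-e_0 .$$
For $t\in U(k)$, let $X_t$ be the group with display $u(t)y_0$. The next lemma is Oort's Cayley–Hamilton calculation [O1].

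**Lemma 5.** *$\Delta(X_t)$ is the sum of $\mathbb R_{\ge0}^2$ and the convex hull of $(a,0)$, $(0,b)$ and the points $(r,s)$ with $t_{rs}\ne0$. Hence $X_t\in N_\xi$ if and only if $t_{rs}=0$ for all $(r,s)\in\alpha$.*

*Proof.* Put $V=pF^{-1}$. We have $e_r=F^re_0$ for $r<a$, and
$$F^ae_0=f_0+\sum_r[t_{r0}]e_r,\qquad f_{s-1}=V\Big(f_s+\sum_r[t_{rs}]e_r\Big),\qquad f_{b-1}=-Ve_0 .$$
So $e_0$ generates the isocrystal, and it is killed by $F^a+V^b-\sum V^s[t_{rs}]F^r$. Multiplying on the left by $F^b$ gives the polynomial
$$F^n+p^b-\sum_{r,s}p^s\,\sigma^{b-s}[t_{rs}]\,F^{b+r-s}.$$
The Newton polygon of the isocrystal is that of this polynomial [De, IV.4]. Nonzero terms with the same power of $F$ have different valuations, so there is no cancellation. The change of coordinates $(r,s)\mapsto(b+r-s,s)$ gives the assertion. ∎

Put $M=p^n-1$ in case (L), and $M=p^g+1$ in case (S). For $z\in\mu_M$, the element
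$$h_z=\mathrm{diag}([z],[z]^p,\dots,[z]^{p^{n-1}})$$
lies in $\Gamma$ and fixes $y_0$. It sends $u(t)y_0$ to $u(t')y_0$, where $t'_{rs}=z^{w_{rs}}t_{rs}$ and
$$w_{rs}=p^r-p^{a+s}\ \text{ in case (L)},\qquad w_{rs}=p^r+p^s\ \text{ in case (S)}.$$

We obtain a map $[U/\mu_M]\to\mathcal D$, smooth near the origin by Lemma 1. By Lemma 5, the inverse image of $N_\xi$ near the origin is a reduced coordinate subspace.

Restrict to the origin $B\mu_M$, whose Chow ring is $\mathbb Z[x]/(Mx)$. The class of the coordinate subspace restricts to the product of its normal weights. The Chern roots of $\omega$ restrict to $-x,-px,\dots,-p^{a-1}x$. Therefore
$$\prod w_{rs}\equiv(-1)^d\,c\,P_\pi\{1,p,\dots,p^{a-1}\}\pmod{M\Lambda}.\tag{5}$$
The product runs over $(r,s)\in\alpha$, with $r\le s$ in case (S). The braces mean evaluation at the given Chern roots.

**Case (L).** The hook-content formula [Ma, I.3, Example 1] says
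$$s_\alpha(1,p,\dots,p^{a-1})=H_\alpha^{-1}\prod_{(r,s)\in\alpha}(p^{a+s}-p^r).$$
So (5) becomes $\Pi\cdot(c-H)\in M\Lambda$, where $\Pi=\prod w_{rs}$. We fix a large $a$. Then $\Pi$ is a nonzero integer independent of $b$.

**Case (S).** The Chern polynomial $C(T)=\prod_{r<g}(1+p^rT)$ satisfies
$$(1+T)C(pT)=(1+p^gT)C(T)\equiv(1-T)C(T)\pmod M.$$
For $i\le d$, its $i$-th coefficient is therefore congruent modulo $M\Lambda$ to
$$q_i=\prod_{l=1}^i\frac{1+p^{l-1}}{1-p^l}.$$
These are the values of the principal specialization of $Q$-functions, for which a hook formula is known [Ka], [Ro]. Here is a short derivation. At these values,
$$Q_{i,j}=q_iq_j\,\frac{p^j-p^i}{1-p^{i+j}}\qquad(i>j\ge0).$$
Indeed, both sides equal $q_i$ for $j=0$, and both satisfy the recursion $Q_{i,j}+Q_{i+1,j-1}=q_iq_j-q_{i+1}q_{j-1}$. Now apply Schur's identity
$$\operatorname{Pf}\Big(\frac{u_j-u_i}{1-u_iu_j}\Big)=\prod_{i<j}\frac{u_j-u_i}{1-u_iu_j}$$
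with $u_i=p^{\kappa_i}$. It gives
$$Q_\kappa=\prod_iq_{\kappa_i}\prod_{i<j}\frac{p^{\kappa_j}-p^{\kappa_i}}{1-p^{\kappa_i+\kappa_j}}=\frac{(-1)^d}{H^{\rm sh}_\kappa}\prod_{(r,s)\in\alpha,\ r\le s}(p^r+p^s).$$
Again (5) becomes $\Pi\cdot(c-H)\in M\Lambda$, where $\Pi=\prod w_{rs}$ is nonzero and independent of $g$.

**Conclusion.** Take $n=2^{i+1}$ in case (L), and $g=2^i$ in case (S). The fixed element $\Pi\cdot(c-H)$ is then divisible in $\Lambda$ by $p^{2^i}+1$ for all large $i$. Each of these numbers has an odd prime factor, and any two have greatest common divisor at most $2$. Only finitely many primes are invertible in $\Lambda$, so $c=H$.

This proves (2), Theorem B, and the first part of Theorem A. ∎

## 6. Complete strata and the supersingular locus

**End of the proof of Theorem A.** Suppose $\xi$ has $p$-rank zero. Let $\mathcal V\subset\mathcal Z$ be the locus of $p$-rank zero, so that $N_\xi\subset\theta^{-1}\mathcal V$. By (3), there is $\gamma\in\mathrm{CH}_*(\mathcal V)$ with $\theta^*\gamma=[N_\xi]$ in $\mathrm{CH}_*(\theta^{-1}\mathcal V)$. By (2) and (3), the image of $\gamma$ in $\mathrm{CH}^*(\mathcal Z)_{\mathbb Q}$ is $HQ_\kappa(\omega)$.

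The map $\mathcal A_g\to\mathcal Z$ extends to $\zeta:\widetilde{\mathcal A}_g\to\mathcal Z$, with $\zeta^*\omega=\mathbb E$ ([EG], [WZ]). Boundary points have positive $p$-rank, so $\zeta^{-1}\mathcal V\subset\mathcal A_g$.

The refined pullback of $\gamma$ is a class on $\zeta^{-1}\mathcal V$, and can be computed on the open neighbourhood $\mathcal A_g$. There it is the flat pullback through $\mathcal D$, namely $[N_\xi]$. Its image on $\widetilde{\mathcal A}_g$ is $\zeta^*(HQ_\kappa(\omega))=HQ_\kappa(\mathbb E)$. ∎

**Proof of the Corollary.** For the supersingular polygon, $\Delta$ is the part of the quadrant where $r+s\ge g$. Hence $\kappa=(g,g-2,\dots)$. Write $H_g=H^{\rm sh}_\kappa$. Then $H_0=1$ and $H_1=m_1$, and for $g\ge2$ cancellation gives
$$\frac{H_g}{H_{g-2}}=\prod_{j\le g,\ j\text{ odd}}(p^j-1)\prod_{g\le j\le2g-2,\ j\text{ even}}(p^j-1)=m_gm_{g-1}.$$
This proves the formula for $[S_g]$.

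The number of components of $S_g$ is $m_g\deg(\lambda_1\cdots\lambda_g)$. This is the count of Li–Oort combined with the classical mass formulas; see [GH, Proposition 3.1].

All components have the same Chern numbers. Indeed, the components of the Rapoport–Zink space form a single orbit [Vi]. At level at least $3$ the uniformizing groups are torsion-free, so each component maps birationally onto its image.

Finally, let $\nu$ have size $\dim S_g$. By Schubert duality [Pr], $Q_\kappa Q_\nu=\lambda_1\cdots\lambda_g$ if the parts of $\nu$ and $\kappa$ are complementary in $\{1,\dots,g\}$, and $Q_\kappa Q_\nu=0$ otherwise. Dividing by the number of components gives the result. ∎

**A check for $g=4$.** This calculation is not used in any proof. The Corollary predicts that on each component
$$\deg\lambda_1^4=8m_1m_2m_3=8(p-1)^4(p+1)(p^2+1)(p^2+p+1).$$
We recompute this, up to perfection and powers of $p$, on the Li–Oort tower of Dieudonné modules $M_0\subset M_1\subset M_2\subset M_3$ [LO].

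* The line $\ell=M_2/FM_3$ moves on a surface in $\mathbb P^3$ with hyperplane class $h$ and $h^2=p^2+1$.
* After blowing up the $\mathbb F_{p^2}$-points, $F\ell+V\ell$ extends to a Lagrangian plane bundle $\mathcal U$. With $w=c_1(\mathcal U^\vee)$ we have $c_2(\mathcal U)=h^2$, $wh=(p+p^{-1})h^2$ and $w^2=2h^2$.
* The module $M_1$ is given by a line, of class $-x$, in a rank $3$ bundle with Chern class $(1-h)/c(\mathcal U)$. It satisfies one equation $\langle u,Fu\rangle=0$, of class $(p+1)x$.
* The module $M_0$ moves in a $\mathbb P^1$-bundle with hyperplane class $y$. Here $y^2=x^2$ and $\lambda_1=(p-1)(w+x+y)$.

The extra components of the tower map to the locus of $a$-number at least $2$ and contribute zero. Pushing forward gives
$$4(p-1)^4(p+1)\int x(x+w)\big((x+w)^2+x^2\big)=8(p-1)^4(p+1)(p+1+p^{-1})(p^2+1).$$
This agrees with the prediction, including the factor $p+1$.

## 7. Inert primes: proof of Theorem C

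We treat all signatures at once, using correspondences that change the signature. Such correspondences appear in [HTX] and [XZ].

### Lattices

Let $\mathbb V$ be a hermitian space of dimension $n$ over $\mathbb Q_{p^2}$. Extend its form to a form $\beta$ on $\mathbb V\otimes_{\mathbb Q_{p^2}}W(k)[1/p]$, linear in the first variable and $\sigma$-linear in the second. Let $a$ range over the integers in $[0,n]$ having the parity of the valuation of $\operatorname{disc}\mathbb V$, and put $b=n-a$.

Let $X_a$ be the perfect scheme of lattices $L$ on which $\beta$ has elementary divisors $1$ with multiplicity $b$ and $p$ with multiplicity $a$. This is the basic affine Deligne–Lusztig variety of the unitary group. By Dieudonné theory it is the perfection of an open and closed piece of the Rapoport–Zink space of signature $(a,b)$, and the other pieces are its translates (cf. [Zh], [FHI]). As recalled in §1, it has pure dimension $d_a=\lfloor ab/2\rfloor$, and its components form $\rho$ orbits under $\mathrm U(\mathbb V)$.

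Let $\mathcal K$ and $\mathcal R$ be the left and right kernels of $\beta$ on $\bar L=L/pL$. Both have rank $a$. We have $\mathcal R=pL^*/pL$, where $L^*=\{u:\beta(L,u)\subset W(k)\}$, and $\mathcal R$ is the Hodge eigenbundle of Theorem C.

We use $\ell$-adic homology of proper perfect schemes, which is the homology of any finite type model. The choice of model only rescales fundamental classes, which does not affect the theorem. Frobenius pullback multiplies $c_i$ by $p^i$.

The form $\beta$ pairs $\bar L/\mathcal K$ perfectly with $\bar L/\mathcal R$, and $p^{-1}\beta$ pairs $\mathcal K$ perfectly with $\mathcal R$. Hence $\mathrm{ch}_i(\bar L)=(-p)^i\mathrm{ch}_i(\bar L)$, and so $c(\bar L)=1$. The classes $s_\nu(\mathcal R^\vee)$ thus satisfy the relations of
$$\mathcal H_a=H^*(\mathrm{Gr}(a,n),\mathbb Q_\ell)\cong\textstyle\bigwedge^a\big(\mathbb Q_\ell[x]/x^n\big).$$
Under this linear identification, $s_\nu$ corresponds to $x^I=x^{i_1}\wedge\dots\wedge x^{i_a}$, where $i_l=\nu_l+a-l$. Let $\delta_I$ be the dual basis.

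Each component $C$ gives a functional $\int_C$ on $\mathcal H_a$. Let $T_a\subset\mathcal H_a^\vee$ be the span of these functionals. Let $B_a$ be the span of the $\delta_I$ belonging to balanced partitions. Components in one orbit give the same functional up to scaling, so $\dim T_a\le\rho=\dim B_a$. **It therefore suffices to prove $B_a\subset T_a$.**

A subset $I\subset\{0,\dots,n-1\}$ is balanced exactly when it is stable under $i\mapsto n-1-i$, with one exception. If $a$ and $b$ are both odd, it contains $n/2-1$, omits $n/2$, and is symmetric elsewhere.

Let $J$ be the set of integers $0\le j<(n-1)/2$, omitting $n/2-1$ in the exceptional case. A balanced set is determined by which of the pairs $\{j,n-1-j\}$, $j\in J$, it contains. Thus
$$B=\bigoplus_aB_a=\bigotimes_{j\in J}\mathbb Q_\ell^2 .$$
Let $E_j$ and $F_j$ be the operators on $B$ that add and remove the $j$-th pair. Put
$$\gamma_j=(-p)^j-(-p)^{n-1-j},\qquad T=\bigoplus_aT_a.$$

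**Lemma 6.** *The graded space $T\cap B$ is stable under $\sum_j\gamma_jF_j$ and $\sum_j\gamma_jE_j$.*

*Proof.* Let $C$ be a component of $X_a$, with $a\ge2$. Let $\mathrm{Fl}\to C$ be the bundle of flags $\mathcal L\subset\mathcal M\subset\mathcal R$ of ranks $1$ and $a-1$. Let $\mathcal L'\subset\mathcal K$ be the annihilator of $\mathcal M$ under $p^{-1}\beta$. Then $\mathcal L'\cong\sigma^*(\mathcal R/\mathcal M)^\vee$.

Let $Y\subset\mathrm{Fl}$ be the locus where $\mathcal L=\mathcal L'$ inside $\bar L$. It is the zero locus of a section of the rank $n-1$ bundle $\mathcal L^\vee\otimes\bar L/\mathcal L'$.

On $Y$, let $u\in L$ lift a local generator of $\mathcal L$, and let $L'$ be generated by $L$ and $p^{-1}u$. The values $\beta(u,L)$ and $\beta(L,u)$ are divisible by $p$. The value $\beta(u,u)$ is divisible by $p^2$, because $\mathcal L'$ annihilates $\mathcal M\supset\mathcal L$. So $\beta$ is integral on $L'$. Also $pL'^*\subset L'$, and the valuation of the discriminant has dropped by $2$. We obtain a morphism $Y\to X_{a-2}$, under which the right kernel pulls back to $\mathcal M/\mathcal L$.

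The localized top Chern class on $Y$ has dimension
$$d_a+(2a-3)-(n-1)=d_{a-2}.$$
Its pushforward $z$ is therefore a linear combination of components of $X_{a-2}$.

To compute $\int_z$, put $x_1=c_1(\mathcal L^\vee)$ and $x_2=c_1((\mathcal R/\mathcal M)^\vee)$. Since $c(\bar L)=1$, the top Chern class is $\sum_{j=0}^{n-1}x_1^{n-1-j}(-px_2)^j$. For $f\in\mathcal H_{a-2}$, the Gysin map of $\mathrm{Fl}\to C$ sends $x_1^ix_2^j\,f((\mathcal M/\mathcal L)^\vee)$ to $\pm x^i\wedge x^j\wedge f$, with a sign depending only on $a$. Hence
$$\int_zf=\pm\int_C\Omega\wedge f,\qquad\Omega=\sum_{0\le j<(n-1)/2}\gamma_j\,x^{n-1-j}\wedge x^j .$$

So contraction with $\Omega$ maps $T_a$ into $T_{a-2}$. On $B_a$, this contraction is $(-1)^a\sum_{j\in J}\gamma_jF_j$. Indeed, the number of elements of a balanced set strictly between $j$ and $n-1-j$ has the parity of $a$. This proves the first assertion.

For the second, pass to the linear dual of $L$ and replace the Gram matrix $A$ by $p\,{}^tA^{-1}$. This identifies $X_a$ with the space $X_b$ of another hermitian space. The new right kernel is $(\bar L/\mathcal R)^\vee$. Since $c(\bar L)=1$, the induced identification $\mathcal H_a\cong\mathcal H_b$ transposes partitions. On subsets it is
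$$I\mapsto\{n-1-i:i\notin I\}.$$
This preserves balanced sets and exchanges $E_j$ with $F_j$. The second assertion follows from the first. ∎

**End of the proof.** The triples $E_j,F_j,[E_j,F_j]$ form commuting copies of $\mathfrak{sl}_2$. Repeated commutators of the two operators in Lemma 6 give nonzero multiples of $\sum\gamma_j^{2l+1}E_j$ and $\sum\gamma_j^{2l+1}F_j$ for all $l\ge0$.

The numbers $|\gamma_j|$ are positive and strictly decreasing in $j$. By the Vandermonde determinant, $T\cap B$ is stable under each $E_j$ and each $F_j$. These operators act irreducibly on $B$, so $T\cap B$ is either $0$ or $B$.

It remains to find one nonzero element. If $a$ is even, take a point of $X_0$. If $b$ is even, take a point of $X_n$.

If both are odd, take a component $C$ of $X_1$, which has dimension $n/2-1$. The map $L\mapsto L^*$ is duality composed with inverse Frobenius. So the class of the line bundle $\mathcal R\cong L^*/L$ is $\pm(1+p^{-1})$ times the ample determinant class of the Witt vector Grassmannian [BS]. Hence $\int_C$ is a nonzero multiple of $\delta_{\{n/2-1\}}\in B_1$.

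Thus $B\subset T$, which proves Theorem C. ∎
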